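\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\begin{center}
{\large\bf On interpolation of Hardy spaces on the polydisc}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The couple of Hardy spaces $(H_p,H_\infty)$ on the torus $\T^n$ is known to be a $\K$-subcouple of $(L_p,L_\infty)$ for $n\le2$. We prove that this is false for every $n\ge4$. For these $n$, no Hardy space generated by a rearrangement invariant space is an interpolation space between $H_p$ and $H_\infty$, apart from the two endpoints. An application to absolutely summing operators on the polydisc algebra is given. The case $n=3$ is left open.
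\end{abstract}

\begin{center}
{\large\bf 1. Introduction}
\end{center}

Let $m$ be the normalized Haar measure on $\T^n$, $L_p=L_p(\T^n,m)$, and $\la f,g\ra=\int f\bar g\,dm$. A trigonometric polynomial is called analytic if its spectrum lies in $\mathbb Z_+^n$. For $1\le p\le\infty$, the Hardy space $H_p$ consists of all functions in $L_p$ with spectrum in $\mathbb Z_+^n$. For $p<1$ it is the closure of the analytic polynomials in $L_p$. Their closure in $L_\infty$ is the polydisc algebra $A$. We write $\|f\|_p$ for the norm of a function in $L_p$ and $|a|_p$ for the norm of a sequence in $l_p$.

The Peetre functional of a couple $(X_0,X_1)$ is
$$
\K(t,x;X_0,X_1)=\inf\{\|x_0\|_{X_0}+t\|x_1\|_{X_1}:\ x=x_0+x_1\},\qquad t>0 .
$$
A couple of subspaces $Y_0\subset X_0$, $Y_1\subset X_1$ is a $\K$-subcouple of $(X_0,X_1)$ (it is also called $\K$-closed) if
$$
\K(t,y;Y_0,Y_1)\le C\,\K(t,y;X_0,X_1)\qquad(y\in Y_0+Y_1,\ t>0).
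$$
For Hardy spaces this means that any decomposition of an analytic function can be replaced by an analytic decomposition with summands of comparable size. The following is known; see the survey \cite{Ki}.

\medskip\noindent{\bf Theorem A.} {\it Let $1\le p<q\le\infty$. Then $(H_p,H_q)$ is a $\K$-subcouple of $(L_p,L_q)$ in each of the following cases:

{\rm(a)} $n=1$ {\rm(P.W.~Jones \cite{Jo}; see also G.~Pisier \cite{Pi});}

{\rm(b)} $q<\infty$ and $n$ is arbitrary {\rm(see \cite{B92,Xu});}

{\rm(c)} $n=2$ {\rm(S.V.~Kislyakov and Q.~Xu \cite{KX}).}}
\medskip

As far as we know, the remaining case $q=\infty$, $n\ge3$ has been open since \cite{KX}; for later work see \cite{KZ}. A failure of interpolation was found in \cite{BM} on the infinite-dimensional torus, where the Riesz projection is unbounded on $L_p$ for $p\ne2$. In this paper we give a negative answer for all $n\ge4$.

Theorem 1 below is an analogue of a result in S.V.~Astashkin's paper \cite{As}. Using the distribution estimate of S.~Montgomery-Smith \cite{MS}, he showed that the $\K$-functional of a Rademacher sum in the couple $(L_\infty,G)$ is equivalent to $\K(t,a;l_1,l_2)$. Here $a$ is the sequence of coefficients and $G$ is the closure of $L_\infty$ in $\exp L^2$. Thus a question about subcouples becomes a comparison of two couples of sequence spaces. We construct a system of analytic polynomials for which the Hardy couple again gives $(l_1,l_2)$, while the Lebesgue couple gives $(l_1,l_\infty)$.

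\begin{theorem}
Let $n\ge4$. For every integer $J\ge2$ there are analytic polynomials $f_1,\dots,f_J$ such that the sums $Ta=\sum_{k=1}^Ja_kf_k$ satisfy
\begin{align}
\K(t,Ta;L_1,L_\infty)&\asymp J^{-1}\K(Jt,a;l_1,l_\infty),\label{KL}\\
\K(t,Ta;H_1,H_\infty)&\asymp J^{-1}\K(Jt,a;l_1,l_2)\label{KH}
\end{align}
for all $a\in\mathbb C^J$ and $t\ge1/J$, with absolute constants. Moreover, $(H_p,H_\infty)$ is not a $\K$-subcouple of $(L_p,L_\infty)$ for any $0<p<\infty$.
\end{theorem}

For $a=(1,\dots,1)$ and $t=J^{-1/2}$, the right-hand sides of (\ref{KL}) and (\ref{KH}) are equal to $J^{-1/2}$ and $1$, respectively.

The failure is not confined to the real method. A Banach space $X$ of measurable functions on $\T^n$ is rearrangement invariant (an r.i.s.) if the conditions $g\in X$ and $f^*\le g^*$ imply $f\in X$ and $\|f\|_X\le\|g\|_X$. Here $f^*$ is the decreasing rearrangement of $|f|$. We assume $\|1\|_X=1$ and put $H_X=H_1\cap X$. An intermediate Banach space is an interpolation space between $H_p$ and $H_\infty$ if every linear operator bounded on these two spaces is bounded on it. By Theorem A, for $n\le2$ all spaces $H_q$ with $p<q<\infty$ have this property.

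\begin{theorem}
Let $n\ge4$, $1\le p<\infty$, and let $X\subset L_p$ be an r.i.s. Then $H_X$ is an interpolation space between $H_p$ and $H_\infty$ if and only if $X=L_p$ or $X=L_\infty$.
\end{theorem}

Interpolation with the endpoint $H_\infty$ is closely related to J.~Bourgain's extension of the Grothendieck--Maurey theorems to the disc algebra. Let $\pi_r(U)$ denote the $r$-summing norm of an operator $U$; for this notion and for cotype see \cite{DJT}.

\medskip\noindent{\bf Theorem B} (\cite{B84}; see also \cite{Ki91}). {\it Let $n=1$. If $1<p<q<\infty$, then for some $\theta\in(0,1)$ and $C>0$ all $p$-summing operators $U$ on $A$ satisfy
\begin{equation}\label{Bo}
\pi_q(U)\le C\,\|U\|^{\theta}\pi_p(U)^{1-\theta}.
\end{equation}
Every bounded operator from $A$ into a space of finite cotype is $r$-summing for some $r<\infty$.}
\medskip

Both assertions fail in four variables.

\begin{theorem}
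Let $n\ge4$.

{\rm(a)} For any $1\le p<q<\infty$ and $0<\theta<1$, there is no constant $C$ such that {\rm(\ref{Bo})} holds for all $p$-summing operators on $A$.

{\rm(b)} For every $2<q<\infty$ there are a uniformly convex Banach space $Y$ of cotype $q$ and a bounded operator from $A$ into $Y$ which is not $r$-summing for any $r<\infty$.
\end{theorem}

Theorems A and B are not used in the proofs. We do use several classical devices. Proposition 1 is a probabilistic form of the Bohr--Saks construction from the theory of strong differentiation \cite{Sa}. Independent variables are replaced by lacunary powers of one variable, as in \cite{B83}. The recursion (\ref{RS}) is of Rudin--Shapiro type and was applied to lacunary coefficients of $H_\infty$ functions by J.~Fournier \cite{Fo}. The diagonal of the bidisc is a known obstruction to interpolation of values by bounded analytic functions \cite{BCL}. The main point here is that two pairs of variables allow the Riesz projection to act as a two-parameter conditional expectation; see (\ref{key}).

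\begin{center}
{\large\bf 2. Proofs}
\end{center}

Fix $J\ge2$. For a positive integer $I$, let $\Omega=\T^{IJ}\times\T^{IJ}$, with points $(\xi,\eta)$ and normalized Haar measure $|\cdot|$. By $E_{\alpha,\beta}$ we denote integration over all $\xi_j$ with $j>\alpha$ and all $\eta_j$ with $j>\beta$. For $0\le i<I$ and $1\le k\le J$ put
$$
\alpha(i,k)=iJ+k,\qquad\beta(i,k)=iJ+J+1-k .
$$
Note that $\alpha(i,k)$ increases and $\beta(i,k)$ decreases with $k$.

\begin{prop}
Let $0<\delta\le1/2$. For a suitable $I$ there are bounded functions $h_i\ge0$ and indicator functions $v_{ik}$ on $\Omega$ with the following properties:

{\rm(i)} $E_{\alpha(i,k),\beta(i,k)}h_i=v_{ik}$;

{\rm(ii)} $v_{ik}v_{i'k'}=0$ whenever $i\ne i'$;

{\rm(iii)} the number $\mu=\sum_i\int_\Omega h_i$ and the function $\nu=\sum_{i,k}v_{ik}$ satisfy
$$
1-\delta\le J\mu\le\frac1{1-\delta},\qquad\int_\Omega|\nu-1|\le3\delta .
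$$
\end{prop}

\begin{proof}
Let $\Gamma\subset\T$ be an arc of measure $\delta$. Let $R_{ik}$ be the set of all $(\xi,\eta)$ such that
$$
\xi_j\in\Gamma\ \text{ for }iJ<j\le\alpha(i,k),\qquad
\eta_j\in\Gamma\ \text{ for }iJ<j\le\beta(i,k).
$$
Then $|R_{ik}|=\delta^{J+1}$. Put
$$
Z_i=\bigcap_{k=1}^JR_{ik},\qquad W_i=\bigcup_{k=1}^JR_{ik},\qquad V_i=\Omega\setminus\bigcup_{l<i}W_l .
$$
The sets $R_{ik}\cap\{\xi_{\alpha(i,k)+1}\notin\Gamma\}$, $k<J$, together with $R_{iJ}$, are pairwise disjoint. Hence the number $\kappa=|W_i|$, which depends only on $J$ and $\delta$, satisfies
\begin{equation}\label{kappa}
(1-\delta)J\delta^{J+1}\le\kappa\le J\delta^{J+1}.
\end{equation}
Choose $I$ so that $(1-\kappa)^I\le\delta$, and define
$$
h_i=\delta^{1-J}\mathbf 1_{V_i\cap Z_i},\qquad v_{ik}=\mathbf 1_{V_i\cap R_{ik}} .
$$

The set $V_i$ depends only on the coordinates with indices $j\le iJ$. The set $Z_i$ is obtained from $R_{ik}$ by imposing $J-1$ further conditions, each of probability $\delta$. All of them concern variables integrated out by $E_{\alpha(i,k),\beta(i,k)}$. This proves (i). The sets $V_i\cap W_i$ are pairwise disjoint, which gives (ii).

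The sets $W_i$ are independent. Therefore
$$
w:=|\{\nu\ge1\}|=\kappa\sum_i|V_i|=1-(1-\kappa)^I\in[1-\delta,1].
$$
On the other hand, by (i),
$$
\int_\Omega\nu=J\mu=J\delta^{J+1}\sum_i|V_i| .
$$
Thus (\ref{kappa}) gives $w\le J\mu\le w/(1-\delta)$. Since $\nu$ takes nonnegative integer values,
$$
\int_\Omega|\nu-1|=(1-w)+(J\mu-w)\le\delta+\frac{\delta}{1-\delta}\le3\delta .\qedhere
$$
\end{proof}

We now transfer this configuration to the torus. From here to the end of the section, $n\ge4$.

\begin{prop}
Let $J\ge2$ and $0<\eps\le1$. There are pairwise orthogonal analytic polynomials $f_1,\dots,f_J$ such that, with $Ta=\sum_ka_kf_k$, the following holds:

{\rm(a)} $\|f_k\|_\infty\le1$ and $(1-\eps)/J\le\|f_k\|_2^2\le\|f_k\|_1\le(1+\eps)/J$;

{\rm(b)} $\int\bigl(\sum_k|f_k|-1\bigr)_+dm\le\eps$;

{\rm(c)} for all $F\in H_\infty$ and $a\in\mathbb C^J$,
$$
|\la F,Ta\ra|\le\frac{1+\eps}J\,|a|_2\,\|F\|_\infty ;
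$$

{\rm(d)} for every $a\in\mathbb C^J$ there is an analytic polynomial $F$ such that
$$
\|F\|_\infty\le\sqrt e\,|a|_2,\qquad\|F-Ta\|_1\le\eps|a|_2 .
$$
\end{prop}

\begin{proof}
Apply Proposition 1 with $\delta=2^{-J}\eps/3$. By (i), $\sum_i\int_\Omega v_{ik}=\mu$ for each $k$. Let $\sigma$ be convolution on $\Omega$ with the product of Fej\'er kernels of degree $D$. This operator is positive, preserves constants and integrals, and commutes with every $E_{\alpha,\beta}$. Fix $D$ so large that
\begin{equation}\label{fejer}
\sum_i\int_\Omega(\sigma v_{ik})^2\ge(1-\delta)\mu\qquad(k=1,\dots,J).
\end{equation}

Put $N=16D$ and $M_j=N^{j+1}/4$. If $\varphi$ is a trigonometric polynomial on $\Omega$, let $\varphi^\sharp$ be the function on $\T^n$ obtained by the substitution
$$
\xi_j=(z_1\bar z_2)^{N^j},\qquad\eta_j=(z_3\bar z_4)^{N^j}.
$$
The substitution preserves products and pointwise inequalities. It sends a monomial $\xi^\gamma\eta^{\gamma'}$ to $z_1^sz_2^{-s}z_3^{s'}z_4^{-s'}$, where $s=\sum_l\gamma_lN^l$ and $s'=\sum_l\gamma'_lN^l$.

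Suppose that $\gamma\ne0$, and let $j$ be the last index with $\gamma_j\ne0$. If all $|\gamma_l|\le2D$, then $|s|\ge N^j-4DN^{j-1}>0$. The same applies to $\gamma'$ and $s'$. Hence
\begin{equation}\label{int}
\int\varphi^\sharp\,dm=\int_\Omega\varphi
\end{equation}
whenever $\varphi$ has degree at most $2D$ in each variable. If all $|\gamma_l|\le D$, we have the sharper bounds
\begin{equation}\label{gap}
M_{j-1}<N^j-2DN^{j-1}\le|s|\le2DN^j=M_j/2,
\end{equation}
and likewise for $s'$.

Consider the characters
$$
\chi_{\alpha,\beta}(z)=(z_1z_2)^{M_\alpha}(z_3z_4)^{M_\beta}.
$$
The monomial $\chi_{\alpha,\beta}\,z_1^sz_2^{-s}z_3^{s'}z_4^{-s'}$ is analytic exactly when $|s|\le M_\alpha$ and $|s'|\le M_\beta$. Let $P$ be the orthogonal projection of $L_2$ onto $H_2$. By (\ref{gap}), for every $\varphi$ of degree at most $D$ in each variable,
\begin{equation}\label{key}
P(\chi_{\alpha,\beta}\,\varphi^\sharp)=\chi_{\alpha,\beta}\,(E_{\alpha,\beta}\varphi)^\sharp .
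\end{equation}
Next, replace $(z_1,z_2,z_3,z_4)$ by $(\lambda z_1,\lambda z_2,\lambda'z_3,\lambda'z_4)$ with $\lambda,\lambda'\in\T$. This leaves every $\varphi^\sharp$ unchanged and multiplies $\chi_{\alpha,\beta}$ by $\lambda^{2M_\alpha}(\lambda')^{2M_\beta}$. Therefore, for every trigonometric polynomial $\varphi$,
\begin{equation}\label{orth}
\int\chi_{\alpha,\beta}\,\overline{\chi_{\alpha',\beta'}}\,\varphi^\sharp\,dm=0
\qquad\text{if }(\alpha,\beta)\ne(\alpha',\beta').
\end{equation}

Write $\chi^{ik}=\chi_{\alpha(i,k),\beta(i,k)}$. These characters are distinct. Define
$$
f_k=\sum_i\chi^{ik}(\sigma v_{ik})^\sharp,\qquad g_k=\sum_i\chi^{ik}(\sigma h_i)^\sharp .
$$
By (\ref{key}) and (i), $Pg_k=f_k$. In particular, $f_k$ is an analytic polynomial. By (\ref{orth}), the $f_k$ are pairwise orthogonal.

\smallskip
(a) By (ii), $|f_k|\le(\sigma\sum_iv_{ik})^\sharp\le1$. Hence (\ref{int}) gives
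$$
\|f_k\|_2^2\le\|f_k\|_1\le\mu\le(1+\eps)/J .
$$
From (\ref{orth}), (\ref{int}) and (\ref{fejer}) we obtain
$$
\|f_k\|_2^2=\sum_i\int_\Omega(\sigma v_{ik})^2\ge(1-\delta)^2/J\ge(1-\eps)/J .
$$

(b) We have $\sum_k|f_k|-1\le(\sigma\nu)^\sharp-1\le(\sigma|\nu-1|)^\sharp$. The last function is nonnegative, and its integral is at most $3\delta\le\eps$.

\smallskip
(c) Put
$$
g=\sum_ka_kg_k=\sum_i(\sigma h_i)^\sharp\sum_ka_k\chi^{ik}.
$$
By (\ref{orth}), the characters $\chi^{i1},\dots,\chi^{iJ}$ are orthogonal with respect to the nonnegative weight $(\sigma h_i)^\sharp$. The Cauchy--Schwarz inequality and (\ref{int}) yield
$$
\int\Bigl|\sum_ka_k\chi^{ik}\Bigr|(\sigma h_i)^\sharp\,dm\le|a|_2\int_\Omega h_i .
$$
Thus $\|g\|_1\le\mu|a|_2$. Since $Pg=Ta$, we have $\la F,Ta\ra=\la F,g\ra$ for $F\in H_\infty$, and (c) follows.

\smallskip
(d) We may assume that $|a|_2=1$. For complex numbers $u_1,\dots,u_J$, set $B_0=0$, $B'_0=1$, and
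\begin{equation}\label{RS}
B_k=B_{k-1}+u_kB'_{k-1},\qquad B'_k=B'_{k-1}-\bar u_kB_{k-1}.
\end{equation}
At the $k$th step the quantity $|B|^2+|B'|^2$ is multiplied by $1+|u_k|^2$. Hence $|B_J|\le\sqrt e$ whenever $|u_k|\le|a_k|$ for all $k$. Expanding the recursion gives
$$
B_J(u)=\sum_\Delta(-1)^r\,u_{k_0}\bar u_{k_1}u_{k_2}\cdots\bar u_{k_{2r-1}}u_{k_{2r}},
$$
where $\Delta=\{k_0<k_1<\dots<k_{2r}\}$ runs over the subsets of $\{1,\dots,J\}$ of odd cardinality.

For $\omega\in\Omega$ and $\zeta=(\zeta_{ik})\in\T^{IJ}$ consider
$$
\sum_iB_J\bigl(a_1\zeta_{i1}v_{i1}(\omega),\dots,a_J\zeta_{iJ}v_{iJ}(\omega)\bigr).
$$
By (ii), at most one summand is nonzero, so this function is bounded by $\sqrt e$. Apply $\sigma$ in the variable $\omega$, make the substitution $\sharp$, and put $\zeta_{ik}=\chi^{ik}$. We obtain a trigonometric polynomial
$$
F=\sum_i\sum_\Delta c_\Delta\,\chi^{ik_0}\overline{\chi^{ik_1}}\cdots\chi^{ik_{2r}}\,(\sigma v_{i\Delta})^\sharp,
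\qquad v_{i\Delta}=\prod_{k\in\Delta}v_{ik},
$$
with $\|F\|_\infty\le\sqrt e$, $|c_\Delta|\le1$, and $c_{\{k\}}=a_k$.

Let us check that $F$ is analytic. Fix $i$ and $\Delta$, and put $\alpha=\alpha(i,k_{2r})$, $\beta=\beta(i,k_0)$. The first and the last character in the product occur without conjugation. Hence the exponents of $z_1$ and $z_2$ in this product are at least $M_\alpha-\sum_{j<\alpha}M_j\ge M_\alpha/2$. Similarly, those of $z_3$ and $z_4$ are at least $M_\beta/2$. The function $\sigma v_{i\Delta}$ depends only on $\xi_j$, $j\le\alpha$, and $\eta_j$, $j\le\beta$. By (\ref{gap}), its monomials have $|s|\le M_\alpha/2$ and $|s'|\le M_\beta/2$. So all exponents occurring in $F$ are nonnegative.

The terms with $r=0$ add up to $Ta$. If $r\ge1$, then $\sum_iv_{i\Delta}\le\mathbf 1_{\{\nu\ge2\}}$. Therefore, by (\ref{int}) and (iii),
$$
\|F-Ta\|_1\le2^J|\{\nu\ge2\}|\le3\cdot2^J\delta=\eps .\qedhere
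$$
\end{proof}

From now on we assume that $\eps\le1/(4J^2)$, and we put
$$
\rho=\frac1{\max(1,\sum_k|f_k|)},\qquad\psi_k=\rho f_k .
$$
By (b),
\begin{equation}\label{psi}
\sum_k|\psi_k|\le1,\qquad\sum_k\|f_k-\psi_k\|_1\le\eps .
\end{equation}

\begin{cor}
The functions $f=\sum_kf_k$ and $\psi=\sum_k\psi_k$ satisfy
$$
\|f\|_\infty\le J,\qquad\|\psi\|_\infty\le1,\qquad\|f-\psi\|_1\le\eps .
$$
The functional $\Lambda F=\la F,\psi\ra$ satisfies
\begin{equation}\label{Lam}
\Lambda f\ge\frac12,\qquad|\Lambda F|\le\|F\|_1\ \ (F\in H_1),\qquad
|\Lambda F|\le\frac2{\sqrt J}\|F\|_\infty\ \ (F\in H_\infty).
\end{equation}
If $X\ne L_\infty$ is an r.i.s.\ and $\eps$ is small enough in terms of $J$ and $X$, then $\|f\|_X\le3$.
\end{cor}

\begin{proof}
The first three estimates follow from (a) and (\ref{psi}). By orthogonality and (a), $\|f\|_2^2\ge1-\eps$. Hence
$$
\Lambda f=\int\rho|f|^2dm\ge1-\eps-J\eps\ge1/2 .
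$$
The bound on $H_1$ holds because $|\psi|\le1$. For $F\in H_\infty$, property (c) gives
$$
|\Lambda F|\le|\la F,f\ra|+\eps\|F\|_\infty\le\bigl((1+\eps)J^{-1/2}+\eps\bigr)\|F\|_\infty\le2J^{-1/2}\|F\|_\infty .
$$

Let $\phi_X(s)$ be the norm in $X$ of the indicator of a set of measure $s$. If $\phi_X(0+)>0$, then $\phi_X(0+)\|x\|_\infty\le\|x\|_X$ for all $x\in X$, so that $X=L_\infty$. Thus $\phi_X(0+)=0$. Since $m\{|f|>2\}\le\eps$, we get $\|f\|_X\le2+J\phi_X(\eps)\le3$ for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
We begin with the upper estimates. Let $a=a^0+a^1$ and $t\ge1/J$, so that $\eps\le t$. By (a), $\|Ta^0\|_1\le2J^{-1}|a^0|_1$. By (\ref{psi}),
$$
\|\rho\,Ta^1\|_\infty\le|a^1|_\infty,\qquad\|(1-\rho)Ta^1\|_1\le\eps|a^1|_\infty .
$$
Consequently,
$$
\K(t,Ta;L_1,L_\infty)\le2J^{-1}|a^0|_1+2t|a^1|_\infty .
$$
Applying (d) to $a^1$ instead, we find
$$
\K(t,Ta;H_1,H_\infty)\le2J^{-1}|a^0|_1+(\eps+t\sqrt e)|a^1|_2\le2J^{-1}|a^0|_1+3t|a^1|_2 .
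$$
Taking infima proves the upper estimates in (\ref{KL}) and (\ref{KH}) with constant $3$.

For the lower estimates, define $SF=\bigl(J\la F,\psi_k\ra\bigr)_{k=1}^J$. From (\ref{psi}) and (a),
$$
|SF|_1\le J\|F\|_1\quad(F\in L_1),\qquad|SF|_\infty\le2\|F\|_\infty\quad(F\in L_\infty).
$$
For analytic functions, (c) and (\ref{psi}) give more:
$$
|SF|_2\le(1+\eps+J\eps)\|F\|_\infty\le2\|F\|_\infty\quad(F\in H_\infty).
$$
By orthogonality, $(STa)_k=J\|f_k\|_2^2\,a_k+J\la Ta,\psi_k-f_k\ra$. Since $\|Ta\|_\infty\le J|a|_\infty$, it follows that
$$
|STa-a|_1\le(J\eps+J^2\eps)|a|_\infty\le\tfrac12|a|_\infty .
$$
Let $r=2$ or $r=\infty$. As $Jt\ge1$, we have $|a|_\infty\le\K(Jt,a;l_1,l_r)$, and hence
$$
\K(Jt,a;l_1,l_r)\le2\,\K(Jt,STa;l_1,l_r).
$$
By the bounds for $S$, the right-hand side is at most $4J\,\K(t,Ta;L_1,L_\infty)$ if $r=\infty$, and at most $4J\,\K(t,Ta;H_1,H_\infty)$ if $r=2$. This proves (\ref{KL}) and (\ref{KH}).

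Finally, let $0<p<\infty$, and take $f$ from Corollary 1. Suppose that $f=F_0+F_1$, where $F_0\in H_p$, $F_1\in H_\infty$, and $\|F_1\|_\infty\le\sqrt J/8$. Then $F_0\in H_\infty$, $\|F_0\|_\infty\le2J$, and by (\ref{Lam})
$$
\|F_0\|_1\ge|\Lambda F_0|\ge1/4 .
$$
Hence $\|F_0\|_p\ge c$ for some $c=c(J,p)>0$ that does not depend on $\eps$. For $t=8c/\sqrt J$ this gives
$$
\K(t,f;H_p,H_\infty)\ge t\sqrt J/8 .
$$
On the other hand, $\|f-\psi\|_1\le\eps$ and $\|f-\psi\|_\infty\le J+1$. So for small $\eps$,
$$
\K(t,f;L_p,L_\infty)\le\|f-\psi\|_p+t\le2t .
$$
The ratio of the two functionals is at least $\sqrt J/16$, and $J$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem 2]
The endpoints are trivially interpolation spaces. Suppose that $X\ne L_\infty$ and that $H_X$ is an interpolation space. By the closed graph theorem (see \cite[Section 2.4]{BL}), there is a constant $C$ such that
$$
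\|U\|_{H_X\to H_X}\le C\max\bigl(\|U\|_{H_p\to H_p},\|U\|_{H_\infty\to H_\infty}\bigr)
$$
for all operators $U$ on the couple.

Let $h\in H_\infty$ with $\|h\|_p=1$. Choose $J$ with $\sqrt J\ge2\|h\|_\infty$, and then take $f$ and $\Lambda$ from Corollary 1 with $\|f\|_X\le3$. By (\ref{Lam}), the rank one operator $UF=(\Lambda F)h$ is a contraction on both $H_p$ and $H_\infty$. Therefore
$$
\tfrac12\|h\|_X\le\|Uf\|_X\le3C .
$$
Thus $\|h\|_X\le6C\|h\|_p$ for all $h\in H_\infty$. Since $H_\infty$ is dense in $H_p$ and $X$ is complete, we obtain $H_p\subset X$.

Now let $x\in L_p$. There is an outer function of the variable $z_1$ whose modulus is equimeasurable with $1+|x|$. It belongs to $H_p$, hence to $X$, and so $x\in X$. Thus $X=L_p$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
We use Pietsch's domination theorem \cite[Chapter 2]{DJT}. For an operator $U$ on $A$, the number $\pi_r(U)$ is the least $C$ such that $\|UF\|\le C\|F\|_{L_r(\lambda)}$ for some probability measure $\lambda$ on $\T^n$ and all $F\in A$. If $\|UF\|$ does not change under translations of $F$, then averaging the $r$th power of this inequality over all translations gives
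\begin{equation}\label{Pietsch}
\|UF\|\le\pi_r(U)\,\|F\|_r\qquad(F\in A).
\end{equation}

(a) Take $f$ and $\Lambda$ from Corollary 1 with $\|f\|_q\le3$. Define $U:A\to C(\T^n)$ by $(UF)(w)=\Lambda(F_w)$, where $F_w(z)=F(w_1z_1,\dots,w_nz_n)$. By (\ref{Lam}),
$$
\|U\|\le2/\sqrt J,\qquad\pi_p(U)\le\pi_1(U)\le1,\qquad\|Uf\|_\infty\ge1/2 .
$$
By (\ref{Pietsch}), $\pi_q(U)\ge1/6$. This contradicts (\ref{Bo}) when $J$ is large.

\smallskip
(b) Let $\theta=1-2/q$, and let $Y=[H_2,A]_\theta$ be the complex interpolation space \cite[Chapter 4]{BL}. Its geometry follows from the standard proof of Clarkson's inequality (cf.\ \cite{CR}). The map $(x,y)\mapsto(x+y,x-y)$ has norm $\sqrt2$ on $l_2^2(H_2)$ and norm $1$ from $l_1^2(A)$ into $l_\infty^2(A)$. Hence it has norm at most $2^{1/q}$ from $l_{q'}^2(Y)$ into $l_q^2(Y)$, where $1/q+1/q'=1$. By H\"older's inequality,
$$
\|x+y\|_Y^q+\|x-y\|_Y^q\le2^{q-1}\bigl(\|x\|_Y^q+\|y\|_Y^q\bigr).
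$$
Thus $Y$ is uniformly convex. Replacing $(x,y)$ by $(x+y,x-y)$, we get
$$
\|x\|_Y^q+\|y\|_Y^q\le\tfrac12\bigl(\|x+y\|_Y^q+\|x-y\|_Y^q\bigr).
$$
Iteration of this inequality shows that $Y$ has cotype $q$.

Let $U$ be the inclusion of $A$ into $Y$, and suppose that $\pi_r(U)<\infty$ for some $r<\infty$. Translations are isometries of $Y$, so (\ref{Pietsch}) applies. Take $f$ and $\Lambda$ from Corollary 1 with $\|f\|_r\le3$. By (\ref{Lam}) and interpolation, the norm of $\Lambda$ on $Y$ is at most $(2/\sqrt J)^\theta$. Therefore
$$
\tfrac12\le\Lambda f\le(2/\sqrt J)^\theta\|f\|_Y\le3\,(2/\sqrt J)^\theta\,\pi_r(U).
$$
This is impossible for large $J$.
\end{proof}

\begin{center}
{\large\bf 3. Final remarks and examples}
\end{center}

\begin{example}
For $n\ge4$, an analytic polynomial can be almost unimodular and yet almost orthogonal to the unit ball of $H_\infty$. Take $f$ from Corollary 1. We have $\|f\|_2^2\ge1-\eps$, $|\psi|\le1$, and $\|f-\psi\|_2^2\le(J+1)\eps$. So, for fixed $J$, $|f|\to1$ in $L_2$ as $\eps\to0$. At the same time, by Proposition 2(c),
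$$
\|f-F\|_2^2\ge1-\eps-4J^{-1/2}\|F\|_\infty\qquad(F\in H_\infty).
$$
Hence, for any prescribed $R$, there is an analytic polynomial that is arbitrarily close in $L_2$ to a unimodular function, while no analytic function bounded by $R$ approximates it appreciably better than zero does.
\end{example}

\begin{example}
For $n\ge4$ there is a single operator that is bounded on $H_1$ and on $H_\infty$, but does not map $H_q$ into $H_r$ for any $q<\infty$ and $r>1$.

Let $\mathcal B$ be the Banach space of operators bounded on both $H_1$ and $H_\infty$. For $j=1,2,\dots$ put
$$
\mathcal B_j=\{U\in\mathcal B:\ \|UF\|_{1+1/j}\le j\|F\|_j\ \text{ for all }F\in H_\infty\}.
$$
This set is closed and absolutely convex. If it had an interior point, it would contain a ball centered at zero. The rank one operators from the proof of Theorem 2, with $p=1$ and $X=L_j$, would then give $\|h\|_{1+1/j}\le C\|h\|_1$ for all $h\in H_\infty$, which is false. By Baire's theorem, some $U\in\mathcal B$ lies in no $\mathcal B_j$. By the closed graph theorem, this $U$ has the required property.
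\end{example}

\begin{rem}
Let $n\ge4$, $1\le p<\infty$, and $0<\theta<1$. By (\ref{Lam}),
$$
\K(2/\sqrt J,f;H_p,H_\infty)\ge1/2 .
$$
So the norm of $f$ in $(H_p,H_\infty)_{\theta,\infty}$ is at least $\frac12(\sqrt J/2)^\theta$. By Corollary 1 and the closed graph theorem, this interpolation space contains no $H_X$ with $X\ne L_\infty$. In particular, it contains no $H_q$ with $q<\infty$.
\end{rem}

\begin{rem}
Our method does not decide the case $n=3$. In (\ref{key}), two variables are needed to cut the spectrum of each parameter from both sides. Two parameters are needed in Proposition 1: for a single filtration, Doob's inequality would give $|\{\nu\ge1\}|\le\mu$, whereas $\mu$ is of order $1/J$. Also, Theorem 3(b) requires $q>2$. It does not decide whether every operator from the polydisc algebra into a space of cotype $2$ is $2$-summing.
\end{rem}

\end{document}
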